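# A sharp dimension-free Lipschitz truncation theorem, and Sobolev embeddings for all log-concave weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let μ be a log-concave measure, finite or infinite. We prove that for every λ > 0, every u ∈ W^{1,1}(μ) coincides with a λ-Lipschitz function outside a set E satisfying λμ(E) ≤ ∫_E |∇u| dμ. The constant 1 is optimal. The theorem extends to BV functions, to Wiener space and to RCD(K,∞) spaces, where it settles the endpoint p = 1 of Lusin–Lipschitz approximation. We deduce Lipschitz rectifiability of sets of finite perimeter in Wiener space, a dimension-free first-order DeVore–Scherer theorem, and concavity of the isoperimetric profile of an RCD(0,∞) space whenever that profile is positive. We also obtain a dimension-free reduction principle for Sobolev inequalities of every order with log-concave weights.

## 1. Introduction

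### Background

Drážný [D] characterized the Sobolev inequalities in rearrangement-invariant (r.i.) spaces on a convex cone with an α-homogeneous weight w such that w^{1/α} is concave. His proof controls the rearrangement u* by the averages
$$|\nabla u|^{**}(t)=\frac1t\int_0^t|\nabla u|^*(s)\,ds .$$
It needs homogeneity twice: for the isoperimetric inequality of [CRS], and for radial test functions. We show that log-concavity alone controls u itself: *outside a set of measure t, the function u is Lipschitz with constant* |∇u|**(t).

Statements of this type are called Lipschitz truncation, or Lusin–Lipschitz, theorems. The best previous results known to me are the following.

- In ℝⁿ, a function u ∈ W^{1,1} agrees with a λ-Lipschitz function outside a set of measure Cₙ‖∇u‖₁/λ (see [L], [AF]). The proof uses maximal functions and the doubling property.
- Without doubling, Ambrosio, Bruè and Trevisan [ABT] treated W^{1,p}, 1 < p < ∞, on Gaussian spaces, and W^{1,2} on RCD(K,∞) spaces.
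- Carbonaro, Tamanini and Trevisan [CTT] extended the RCD result to 1 < p < ∞. Shaposhnikov [S] reached |∇u| ∈ L log L on Gaussian spaces.

The cases W^{1,1} and BV remained open on Wiener space and on RCD(K,∞) spaces.

### Setting

Throughout, (M,d,μ) is one of the following.

- An RCD(K,∞) space with full support. Put κ = max(−K,0).
- An abstract Wiener space with Cameron–Martin space H and d(x,y) = |x−y|_H ∈ [0,∞]. Put κ = 0.

The first class contains, with κ = 0, the **Euclidean case**: M is the closure of an open convex set Ω ⊂ ℝⁿ, and dμ = w dx with w positive and log-concave on Ω. This includes all the weights in [D].

Write
$$|Du|=(|\nabla u|^2+\kappa u^2)^{1/2},$$
so that |Du| = |∇u| in the Euclidean and Wiener cases. The space W^{1,1} is the closure of {u ∈ W^{1,2} : u, |∇u| ∈ L¹} under ‖u‖₁ + ‖∇u‖₁. For u ∈ L¹ put
$$\operatorname{Var}(u)=\inf\{\liminf_k\|\nabla u_k\|_1:\ u_k\in W^{1,2},\ u_k\to u\text{ in }L^1\}.$$
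Then BV = {Var < ∞} and Per(A) = Var(1_A). These are the usual notions on Wiener space [AMMP]. They are also the usual ones in the Euclidean case, where smooth functions are dense: cut off, dilate slightly about a point of Ω, and mollify.

### Results

**Theorem 1.** Let λ > 0.

(a) If u ∈ W^{1,1} or u ∈ W^{1,2}, there are a λ-Lipschitz function v and a set E of finite measure such that u = v outside E and
$$\lambda\,\mu(E)\le\int_E|Du|\,d\mu .$$

(b) If u ∈ BV, there is a λ-Lipschitz function v with λμ{u ≠ v} ≤ Var(u) + √κ‖u‖₁.

This is a form of Riesz's rising sun lemma in arbitrary dimension. To my knowledge, even a dimension-free constant is new for Lebesgue measure on ℝⁿ.

The constant is optimal in every Euclidean case. Take u = Λ(1−|x−x₀|)₊ with x₀ ∈ Ω and Λ > λ. Every λ-Lipschitz function differs from u almost everywhere on {u > 0}, which has measure ‖∇u‖₁/Λ. Now let Λ ↓ λ.

**Corollary 2.** If u ∈ W^{1,1} or u ∈ W^{1,2}, there is g ≥ 0 with g* ≤ 4|Du|** such that
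$$|u(x)-u(y)|\le d(x,y)\max\{g(x),g(y)\}\qquad\text{whenever }0<d(x,y)<\infty .$$
In particular ‖g‖_{L^{1,∞}} ≤ 4‖Du‖₁, and ‖g‖_p ≤ 4p(p−1)⁻¹‖Du‖_p for p > 1. For u ∈ BV the pointwise inequality holds with ‖g‖_{L^{1,∞}} ≤ 4(Var(u) + √κ‖u‖₁).

**Corollary 3.** In the Euclidean case, let u ∈ W^{1,1}_loc(Ω) with |∇u| ∈ L¹+L^∞. For 0 < t < μ(Ω) there is v with
$$\operatorname{Lip}(v)\le|\nabla u|^{**}(t),\qquad \mu\{u\ne v\}\le t .$$
Moreover, for all t > 0,
$$\int_0^t|\nabla u|^*\le\inf_{u=u_0+u_1}\big(\|\nabla u_0\|_1+t\|\nabla u_1\|_\infty\big)\le3\int_0^t|\nabla u|^* .$$

Such K-functional formulas were known for Lebesgue measure [DS] and under doubling and Poincaré assumptions [Ba]. There the constants depend on the dimension or on the doubling and Poincaré constants.

**Theorem 4.** The perimeter measure of a set of finite perimeter in Wiener space is concentrated on countably many graphs of H-Lipschitz functions defined on closed hyperplanes.

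This is the Wiener-space form of De Giorgi's rectifiability theorem. Ambrosio, Miranda and Pallara [AMP] obtained graphs of Sobolev functions, leaving the Lipschitz statement open.

Define the lower semicontinuous isoperimetric profile by
$$I(t)=\inf\{\liminf_k\operatorname{Per}(A_k):\ \mu(A_k)\to t\},\qquad 0<t<\mu(M).$$

**Theorem 5.** On an RCD(0,∞) space, I is concave provided it has no zero. It has no zero if μ(M) < ∞.

Concavity was known for smooth spaces of finite measure and for log-concave probability measures (see [M1] for the history). It was also known for non-collapsed RCD(0,N) spaces with a uniform lower bound on the volume of unit balls [APPS]. Our proof uses neither existence nor regularity of isoperimetric sets.

Finally we return to the problem of [D], in the general Euclidean case. Let X and Y be r.i. spaces, identified with their representation spaces on (0,μ(Ω)). Put ℓ = μ(Ω)/2 ∈ (0,∞], and measure ∇ᵏu in the Hilbert–Schmidt norm. Let S_m be the best constant in
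$$\|u\|_Y\le S_m\|\nabla^mu\|_X$$
among all u ∈ W^{m,1}_loc(Ω) with |∇ᵏu|*(ℓ) = 0 for 0 ≤ k < m. For ℓ = ∞ this condition is read as a limit and gives the class V₀ᵐX of [D]. For ℓ < ∞ it says that u vanishes on at least half of the space. Put
$$r(t)=\frac t{I(t)},\qquad T_mf(t)=1_{(0,\ell)}(t)\int_t^\ell f(s)\,r(s)^m\frac{ds}s,\qquad Qf(t)=\int_t^{\mu(\Omega)}f(s)\frac{ds}s .$$

**Theorem 6.** (a) If I has a zero, then S_m = ∞ for all X, Y and m. If I has no zero and q = ‖Q‖_{Y→Y} < ∞, then
$$c_m\,q^{-2}\,\|T_m\|_{X\to Y}\le S_m\le C_m\,q^{m-1}\,\|T_m\|_{X\to Y},$$
where c_m, C_m > 0 depend only on m.

(b) The assumption q < ∞ cannot be dropped. There is a log-concave measure on a planar disc for which, with X = Y = L^∞, we have S₁ < ∞ but T₁ is unbounded.

The condition q < ∞ holds, for example, for Lebesgue and Lorentz spaces with finite first exponent and for Δ₂ Orlicz spaces. The space X is arbitrary. On cones, T_m is a multiple of the operator in [D].

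For finite measures, sufficiency of a one-dimensional inequality is due to Cianchi, Pick and Slavíková [CPS]. Necessity was known, for all Y, in special geometries such as Lipschitz and John domains [KP, CPS], certain product measures [CPS] and cones [D]. First-order equivalences for Orlicz–Sobolev inequalities under convexity are in [M2].

### Method

The function v in Theorem 1 is the L²-nearest λ-Lipschitz function to u. This projection is familiar from sandpile models [P]. We prove an energy inequality for it, by the invariance argument of Brezis–Stampacchia [BSt] and Ouhabaz [O]. We then show that the gradient constraint is saturated wherever the projection changes u. Together these two facts bound the exceptional set.

Related ideas are the BV estimate for Wasserstein projections [DMSV] and the obstacle-problem Calderón–Zygmund decompositions in [CCLZ] and the work cited there.

## 2. The projection

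Let P_t be the heat semigroup, or the Ornstein–Uhlenbeck semigroup on Wiener space. It is symmetric and Markov. We use the following standard facts ([AGS, §§4, 6]; [Bo, Ch. 5] and [ES]).

- **(F1)** W^{1,2} is a Hilbert space and the chain rule holds. Gradients are local: |∇f| = 0 a.e. on each set {f = c}.
- **(F2)** |∇P_t f|² ≤ e^{2κt} P_t(|∇f|²) for f ∈ W^{1,2}.
- **(F3)** If f ∈ L² ∩ L^∞, then P_t f ∈ W^{1,2} and |∇P_t f| ≤ e^{κt}(2t)^{−1/2}‖f‖_∞.
- **(F4)** If f ∈ W^{1,2} and |∇f| ≤ λ, then f has a λ-Lipschitz Borel representative.

Write ⟨·,·⟩ for the L² product, and set
$$Df\cdot Dg=\nabla f\cdot\nabla g+\kappa fg,\qquad\mathcal E(f,g)=\int Df\cdot Dg\,d\mu .$$
The semigroup of 𝓔 is P̃_t = e^{−κt}P_t. By (F2) and Jensen's inequality,
$$|D\tilde P_tf|^2\le P_t(|Df|^2).\tag{1}$$
The set 𝒞_λ = {z ∈ W^{1,2} : |Dz| ≤ λ} is convex and closed in W^{1,2}. By (1) it is invariant under P̃_t.

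**Proposition 7.** Every u ∈ W^{1,2} has a unique L²-nearest point v = Π_λu in 𝒞_λ. With E = {u ≠ v}:

1. 𝓔(v,v) ≤ 𝓔(u,v).
2. |Dv| = λ a.e. on E.
3. μ(E) < ∞, λμ(E) ≤ ∫_E |Du| dμ, and ‖Dv‖₁ ≤ ‖Du‖₁.

*Proof.* By scaling take λ = 1, and write 𝒞 = 𝒞₁.

*Existence and the energy inequality.* For 0 < ε ≤ 1 let a_ε = ⟨·,·⟩ + ε𝓔, an equivalent scalar product on W^{1,2}. Let v_ε be the a_ε-nearest point to u in 𝒞. Then
$$a_\varepsilon(u-v_\varepsilon,z-v_\varepsilon)\le0\qquad(z\in\mathcal C).$$
The resolvent J_ε = ∫₀^∞ e^{−s}P̃_{εs} ds preserves 𝒞 and satisfies a_ε(f,J_εg) = ⟨f,g⟩. Taking z = J_εv_ε gives −ε𝓔(u−v_ε,v_ε) ≤ 0. Thus
$$\mathcal E(v_\varepsilon,v_\varepsilon)\le\mathcal E(u,v_\varepsilon).$$
Also ‖u−v_ε‖₂² ≤ a_ε(u−z,u−z) for every z ∈ 𝒞. These two inequalities show that (v_ε) is bounded in W^{1,2}.

Let v ∈ 𝒞 be a weak limit point as ε → 0. By lower semicontinuity, v satisfies statement 1 and minimizes ‖u−z‖₂ over 𝒞. The minimizer is unique by strict convexity, and b = u−v satisfies
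$$\langle b,z-v\rangle\le0\qquad(z\in\mathcal C).\tag{2}$$

*Saturation.* Fix a set A of finite measure and put f = (1−|Dv|²)1_A. Then f ≥ 0 and |Dv|² + f ≤ 1, so (1) gives
$$|D\tilde P_tv|\le(1-P_tf)^{1/2}\le1-\tfrac12P_tf .$$
Let h_t = (P_t f)² ∈ W^{1,2}. By (F3), for 0 < t ≤ 1,
$$|Dh_t|\le\big(2|\nabla P_tf|+\sqrt\kappa\,\big)P_tf\le Ct^{-1/2}P_tf,$$
where C depends only on κ. Hence both functions
$$\tilde P_tv\pm\frac{\sqrt t}{2C}\,h_t$$
belong to 𝒞. Inserting them in (2) yields
$$|\langle b,h_t\rangle|\le2C\,t^{-1/2}\langle b,v-\tilde P_tv\rangle .$$
Since b, v ∈ W^{1,2}, we have t⁻¹⟨b,v−P̃_t v⟩ → 𝓔(b,v) as t → 0. So the right side tends to 0. Also h_t → f² in L². Therefore
$$\int_A b\,(1-|Dv|^2)^2\,d\mu=0 .$$
As A is arbitrary, statement 2 follows.

*The exceptional set.* By statement 2, μ(E) ≤ 𝓔(v,v) < ∞. By locality, |Db| = 0 a.e. outside E. Hence
$$0\le\mathcal E(b,v)=\int_E\big(Du\cdot Dv-|Dv|^2\big)\,d\mu\le\int_E(|Du|-1)\,d\mu .$$
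Since |Dv| = 1 on E and |Dv| = |Du| outside E, this also gives ‖Dv‖₁ ≤ ‖Du‖₁. ∎

*Remark.* The same proof applies to maps u = (uⁱ) into a separable Hilbert space, with |Du|² = Σ|Duⁱ|². In the saturation step one perturbs one coordinate at a time.

**Lemma 8.** Let u₁, u₂ ∈ W^{1,2} and v_i = Π_λu_i.

- If κ = 0, then ‖v₁−v₂‖₁ ≤ ‖u₁−u₂‖₁.
- If κ > 0, then ‖v₁−v₂‖₂² ≤ 2λκ^{−1/2}‖u₁−u₂‖₁.

*Proof.* Suppose that v₁−z and v₂+z both lie in 𝒞_λ. Adding the two corresponding instances of (2) gives
$$\langle v_1-v_2,z\rangle\le\langle u_1-u_2,z\rangle\le\|z\|_\infty\|u_1-u_2\|_1 .$$
If κ > 0, take z = v₁−v₂ and use |v_i| ≤ λκ^{−1/2}.

If κ = 0, let z be v₁−v₂ truncated at ±ε. At almost every point, the gradients of v₁−z and v₂+z each equal ∇v₁ or ∇v₂, so this z is allowed. Divide by ε and let ε ↓ 0. ∎

## 3. Proofs of Theorem 1 and its corollaries

**Proof of Theorem 1.** For u ∈ W^{1,2}, use Proposition 7 and (F4).

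Otherwise choose u_k ∈ W^{1,2} with u_k → u in L¹. In case (a) require |Du_k| → |Du| in L¹. In case (b) require ‖∇u_k‖₁ → Var(u). Let v_k be a λ-Lipschitz representative of Π_λu_k, and let E_k = {u_k ≠ v_k}.

By Lemma 8, (v_k) is Cauchy in L¹ or in L². Pass to a subsequence along which u_k, v_k and, in case (a), |Du_k| converge a.e. Define v = lim sup v_k where this is finite, and v = 0 elsewhere. Finiteness at x implies finiteness at every y with d(x,y) < ∞, so v is λ-Lipschitz. Moreover,
$$1_{\{u\ne v\}}\le\liminf_k1_{E_k}\quad\text{a.e.}$$
Fatou's lemma and Proposition 7 give λμ{u ≠ v} ≤ lim inf ‖Du_k‖₁. This proves (b).

In case (a), locality gives {|Du_k| > λ} ⊂ E_k up to a null set. So the inequality λμ(E_k) ≤ ∫_{E_k}|Du_k| dμ can be written as
$$\int_{E_k}(\lambda-|Du_k|)_+\,d\mu\le\int(|Du_k|-\lambda)_+\,d\mu .$$
By Fatou's lemma the same holds with u and {u ≠ v} in place of u_k and E_k. This is the assertion for the set E = {u ≠ v} ∪ {|Du| > λ}, which has finite measure. ∎

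For the corollaries we use the Hardy–Littlewood inequality in the form
$$\int_Ff\,d\mu\le\max\{t,\mu(F)\}\,f^{**}(t)\qquad(f\ge0).\tag{3}$$

**Proof of Corollary 2.** For j ∈ ℤ let E_j be the exceptional set of Theorem 1 at λ = 2ʲ. Put g = sup_j 2^{j+1}1_{E_j}. If g(x), g(y) ≤ 2ʲ, then x, y ∉ E_j, so |u(x)−u(y)| ≤ 2ʲd(x,y). This gives the pointwise inequality.

Fix t and put a = |Du|**(t), which we may assume positive. If 2ⁱ > a, then Theorem 1 and (3) force μ(E_i) < t, and then μ(E_i) ≤ 2⁻ⁱat. Choose j with 2a ≤ 2ʲ < 4a. Then
$$\mu\{g>2^j\}\le\sum_{i\ge j}2^{-i}at\le t,$$
so g*(t) ≤ 4a. The L^p bound follows from Hardy's inequality. For u ∈ BV, use the same sum with a = (Var(u)+√κ‖u‖₁)/t. ∎

**Proof of Corollary 3.** Put a = |∇u|**(t). Exhaust Ω by increasing convex open sets Ω_k ⋐ Ω. Apply Theorem 1 on (Ω_k,μ) with λ = a+1/k, obtaining functions v_k. By (3), the exceptional sets have measure less than t.

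Fix a set B ⋐ Ω with μ(B) > t on which u is bounded. For large k, v_k agrees with u somewhere in B. By Arzelà–Ascoli, a subsequence converges locally uniformly to an a-Lipschitz function v. Fatou's lemma gives μ{u ≠ v} ≤ t.

By locality and (3),
$$\|\nabla(u-v)\|_1\le\int_{\{u\ne v\}}(|\nabla u|+a)\,d\mu\le2at .$$
This proves the upper bound for t < μ(Ω). For t ≥ μ(Ω), take u₁ = 0. The lower bound follows from |∇u| ≤ |∇u₀| + ‖∇u₁‖_∞. ∎

## 4. Rectifiability: proof of Theorem 4

Choose an orthonormal basis of H whose coordinate functionals extend continuously to M. For a basis vector h, write M = M_h ⊕ ℝh, where M_h is the kernel of its functional. Then μ = μ_h ⊗ γ, where γ is the standard Gaussian measure on ℝ. The pair (M_h,μ_h) is a Wiener space with Cameron–Martin space h^⊥.

Let A have finite perimeter, and put A_y = {s : y+sh ∈ A}. We use the slicing theorem [AMMP; AMP]. The perimeter measure is the total variation of an H-valued measure. Its h-component σ_h is the integral, with respect to dμ_h(y), of the one-dimensional Gaussian derivative measures of 1_{A_y}. In particular, for a.e. y the slice A_y is equivalent to a locally finite union of intervals. A Borel set that contains the endpoints of A_y for a.e. y carries σ_h.

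For rationals a < b, define
$$f_{a,b}(y)=\gamma\big(A_y\cap(a,b)\big).$$
If u_k → 1_A in L¹, then the functions ∫_a^b u_k(y+sh) dγ(s) converge to f_{a,b} in L¹(μ_h). Their gradients have L¹ norm at most ‖∇u_k‖₁. So f_{a,b} ∈ BV(M_h).

Apply Theorem 1(b) with λ = 1, 2, …. We obtain Lipschitz functions v_{a,b,j} on M_h such that, for a.e. y and all rational a < b, we have f_{a,b}(y) = v_{a,b,j}(y) for some j.

The maps s ↦ γ((a,s)) and s ↦ γ((s,b)) are bi-Lipschitz on [a,b]. Extend their inverses to Lipschitz functions F⁺_{a,b} and F⁻_{a,b} on ℝ. If s is an endpoint of A_y, there are rationals a < s < b such that A_y ∩ (a,b) is equivalent to (a,s) or to (s,b). Then s = F^±_{a,b}(f_{a,b}(y)) for one of the two signs.

Thus σ_h is carried by the graphs of the countably many Lipschitz functions F^±_{a,b} ∘ v_{a,b,j}. The union of these graphs over all basis vectors h carries every component, and hence carries the perimeter measure. ∎

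## 5. The isoperimetric profile: proof of Theorem 5

Here κ = 0. Set I(0) = 0, and I(μ(M)) = 0 if μ is finite. We need three observations.

**Coarea.** For v ≥ 0 in W^{1,2} and 0 ≤ a < b ≤ ∞,
$$\int_a^bI(\mu\{v>\tau\})\,d\tau\le\int_{\{a<v\le b\}}|\nabla v|\,d\mu .\tag{4}$$
Indeed, min{1,(v−τ)₊/ε} → 1_{{v>τ}} in L¹ as ε → 0. So Per{v > τ} ≤ −(d/dτ)∫_{{τ<v≤b}}|∇v| dμ for a.e. τ ∈ (a,b). In the Euclidean case the same argument covers all nonnegative v ∈ W^{1,1}_loc whose positive superlevel sets have finite measure.

**Almost optimal functions.** If I(t) < ∞, there are u_k ∈ W^{1,2} with
$$0\le u_k\le1,\quad\mu\{u_k>0\}\to t,\quad\mu\{u_k=1\}\to t,\quad\limsup_k\|\nabla u_k\|_1\le I(t).\tag{5}$$
To see this, replace an approximation f of 1_A by min{1,(f−ε)₊/(1−2ε)}. This function equals 1_A outside a set of measure at most ‖f−1_A‖₁/ε. Then take a diagonal sequence.

**Conservation of mass.** If u ∈ W^{1,2} ∩ L¹ takes values in [0,1], then so does v = Π_λu, and ∫v = ∫u.

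The first claim holds because truncating v to [0,1] does not increase its distance from u. For the second, v ∈ L¹ by Lemma 8. Fix o ∈ M and c ∈ ℝ, insert z = c(1−d(·,o)/R)₊ in (2), and let R → ∞. This gives c∫(u−v) dμ ≤ ⟨u−v,v⟩ for every c, so ∫(u−v) dμ = 0.

*Proof of concavity.* Suppose I is not concave. Then there are a < b in (0,μ(M)) and an affine function L such that I−L is nonnegative at a and b, and negative somewhere between them. For small η > 0, the lower semicontinuous function I(t) − L(t) + η(t−a)(b−t) has a negative minimum on [a,b], attained at an interior point t₀. Hence, for some p ∈ ℝ,
$$I(t)\ge I(t_0)+p(t-t_0)+\eta(t-t_0)^2\qquad(a\le t\le b).\tag{6}$$

Take u_k as in (5) for t₀. Fix λ with I(t₀)/λ < min{t₀−a, b−t₀}. Put v_k = Π_λu_k and ν_k(τ) = μ{v_k > τ}. By Proposition 7, lim sup μ{u_k ≠ v_k} ≤ I(t₀)/λ. So for large k we have ν_k(τ) ∈ [a,b] for all τ ∈ (0,1). Moreover,
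$$\int_0^1\nu_k\,d\tau=\int u_k\,d\mu\to t_0,\qquad\int_0^1I(\nu_k)\,d\tau\le\|\nabla v_k\|_1\le\|\nabla u_k\|_1\le I(t_0)+o(1).$$
Together with (6), this gives ∫₀¹(ν_k−t₀)² dτ → 0. The ν_k are monotone, so ν_k → t₀ uniformly on [1/3,2/3]. By (6) and (4),
$$\tfrac13I(t_0)\le\liminf_k\int_{1/3}^{2/3}I(\nu_k)\,d\tau\le\lim_k\lambda\big(\nu_k(\tfrac13)-\nu_k(\tfrac23)\big)=0 .$$
So I has a zero.

*Proof of positivity.* Suppose μ(M) < ∞ and I(t) = 0 for some t ∈ (0,μ(M)). Take u_k as in (5). Choose λ_k → 0 with ‖∇u_k‖₁/λ_k → 0, and put v_k = Π_{λ_k}u_k. Then μ{v_k = 1} → t and μ{v_k = 0} → μ(M)−t. For large k both sets meet one fixed large ball. This contradicts Lip(v_k) → 0. ∎

## 6. The reduction principle: proof of Theorem 6(a)

We use standard facts about r.i. spaces [BS]: duality with the associate space, the Hardy–Littlewood–Pólya principle, and the bound c for the norm of the dilation f ↦ f(·/c), c ≥ 1. Constants C_m depend only on m. If ℓ = ∞, read (0,ℓ] as (0,∞).

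### Test functions

The next lemma replaces the radial test functions of [D].

**Lemma 9.** Let t ∈ (0,ℓ] and λ > 10·I(t/2)/t. There is a smooth φ with values in [0,1] such that
$$\mu\{\varphi\ne0\}\le t,\qquad\mu\{\varphi=1\}\ge t/5,\qquad|\nabla^m\varphi|\le C_m\lambda^m .$$

*Proof.* By (5), choose u with values in [0,1] such that μ{u > 0} ≤ 3t/5, μ{u = 1} ≥ 2t/5 and ‖∇u‖₁ ≤ λt/10. For v = Π_λu, Proposition 7 gives
$$\mu\{u\ne v\}\le t/10,\qquad\int|\nabla v|^2d\mu\le\lambda^2t/10 .$$

We smooth v with the two Gaussian operators studied in [KPu]. Let p be the centered Gaussian density on ℝⁿ with covariance τ·Id, where τ = 1/(9λ²). Define
$$Z(y)=\int p(y-x)\,d\mu(x),\quad d\mu_y(x)=\frac{p(y-x)}{Z(y)}\,d\mu(x),\quad F(y)=\int v\,d\mu_y,\quad\psi=F*p .$$
Here Z is finite because a log-concave weight grows at most exponentially. The Brascamp–Lieb inequality [BL] bounds the variance of v under μ_y by τ∫|∇v|² dμ_y. With Jensen's inequality this gives
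$$\int|\psi-v|^2d\mu\le\iint|F(y)-v(x)|^2\,d\mu_y(x)\,Z(y)\,dy\le\tau\int|\nabla v|^2d\mu\le\frac t{90}.$$
By Chebyshev's inequality, |ψ−u| < 1/3 outside a set of measure at most t/5.

Since 0 ≤ F ≤ 1, Bessel's inequality for the Hermite expansion of z ↦ F(x+√τ z) gives τᵏ|∇ᵏψ(x)|² ≤ k!. Take φ = χ∘ψ, where χ: ℝ → [0,1] is a fixed smooth function equal to 0 below 1/3 and to 1 above 2/3. The chain rule gives the derivative bound, because the Hilbert–Schmidt norm is multiplicative on tensor products. ∎

If I(t₀) = 0, then ℓ = ∞ by Theorem 5. Lemma 9 with t = 2t₀ and λ → 0 then shows that S_m = ∞.

From now on I > 0. It is finite, as one sees by testing with balls, and concave by Theorem 5. If ℓ < ∞, it is symmetric about ℓ. Hence both I and r are nondecreasing on (0,ℓ]. In particular r(cs) ≤ c·r(s) for c ≥ 1 and cs ≤ ℓ.

For nonincreasing h ≥ 0, define
$$\mathcal Ah(t)=\frac1t\int_0^th,\qquad R_kh(t)=\sup_{s\in(0,\ell],\ s\ge t}r(s)^kh(s).$$
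Both are nonincreasing, and 𝒜h ≥ h. For σ < t ≤ ℓ we have R_kh(σ) ≤ R_kh(t) + r(t)ᵏh(σ). Averaging over σ gives the first inequality below. The second follows from the monotonicity of r:
$$\mathcal AR_kh\le2R_k\mathcal Ah,\qquad r\,R_kh\le R_{k+1}h\qquad\text{on }(0,\ell].\tag{7}$$
By Fubini's theorem, ‖𝒜‖_{Y′→Y′} = q and
$$\int h\,T_mf=\int_0^\ell f\,r^m\,\mathcal Ah .\tag{8}$$

### The upper bound

We iterate a first-order estimate, as in [CPS]. Let F ≥ 0 belong to W^{1,1}_loc, with F*(ℓ) = 0, and put ν(τ) = μ{F > τ}. By (4), for every t,
$$\int_{\{\nu\le t\}}I(\nu(\tau))\,d\tau\le\int_{\{F>F^*(t)\}}|\nabla F|\,d\mu\le\int_0^t|\nabla F|^* .$$
Suppose h and h̃ are nonnegative and nonincreasing, with r𝒜h ≤ h̃ on (0,ℓ]. Applying the layer-cake formula to F* and then to h̃, we get
$$\int_0^\ell F^*h=\int_0^\infty\!\!\int_0^{\nu(\tau)}h\;d\tau\le\int_{\{\nu>0\}}\tilde h(\nu)\,I(\nu)\,d\tau\le\int_0^\ell|\nabla F|^*\,\tilde h .\tag{9}$$

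Let g ≥ 0 be nonincreasing with ‖g‖_{Y′} ≤ 1, and put g_k = R_k𝒜ᵏg. By (7), r𝒜g_k ≤ 2g_{k+1}. Apply (9) successively to F = |∇ᵏu| for 0 ≤ k < m, using |∇F| ≤ |∇^{k+1}u|. This yields
$$\int u^*g\le2^m\int_0^\ell|\nabla^mu|^*\,g_m .$$

Put G = rᵐ(𝒜ᵐg)1_{(0,ℓ]}. On (s/2,s) we have G ≥ 2⁻ᵐG(s). Hence g_m(t) ≤ 2ᵐG*(t/3). By (8),
$$\|g_m\|_{X'}\le3\cdot2^m\|G\|_{X'}\le3\cdot2^mq^{m-1}\|T_m\| .$$
Taking the supremum over g gives S_m ≤ 3·4ᵐq^{m−1}‖T_m‖.

### The lower bound

We first show that for finite sums with β_j ≥ 0 and s_j ∈ (0,ℓ],
$$\Big\|\sum\beta_j\,r(s_j)^m1_{(0,s_j)}\Big\|_Y\le C_m\,q\,S_m\Big\|\sum\beta_j1_{(0,s_j)}\Big\|_X .\tag{10}$$
Replace each s_j by the power of two t_j ∈ (s_j/4, s_j/2], and merge equal terms. This does not increase the right side. It decreases the left side by a factor of at most 4^{m+1}. So it suffices to treat distinct powers of two t₁ < … < t_N ≤ ℓ/2.

Let φ_j be given by Lemma 9 with t = t_j and λ = 20/r(t_j). Put c_j = β_j r(t_j)ᵐ and u = Σc_jφ_j. Then μ{u ≠ 0} ≤ 2t_N ≤ ℓ, so u is admissible. Almost everywhere, |∇ᵐu| ≤ C_m Σβ_j1_{{φ_j≠0}}. The Hardy–Littlewood–Pólya principle gives
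$$\|\nabla^mu\|_X\le C_m\Big\|\sum\beta_j1_{(0,t_j)}\Big\|_X .$$

Since Σ_{i<j} t_i ≤ t_j, we can successively choose disjoint sets B_j ⊂ {φ_j = 1} of measure t_j/10. Then u ≥ Σc_j1_{B_j}, and this sum is equimeasurable with z = Σc_j1_{(t_j/10, t_j/5)}. Also Qz ≥ (log 2)Σc_j1_{(0,t_j/10)}. Consequently
$$\Big\|\sum c_j1_{(0,t_j)}\Big\|_Y\le\frac{10\,q}{\log2}\,\|u\|_Y ,$$
which proves (10).

Now let f ≥ 0, and let g ≥ 0 be nonincreasing with ‖g‖_{Y′} ≤ 1. By (8) and the Hardy–Littlewood inequality,
$$\int g\,T_mf\le\int_0^\ell f^*\,R_m\mathcal Ag .$$
To bound the right side we may assume, by monotone convergence, that f* = Σb_j1_{(0,a_j)} is a finite sum with b_j ≥ 0 and a_j ∈ (0,ℓ]. By (7), the right side is then at most
$$2\sum b_ja_j\,(R_m\mathcal A^2g)(a_j)=2\sup_{a_j\le s_j\le\ell}\int\mathcal Ag\cdot\sum\beta_j\,r(s_j)^m1_{(0,s_j)},\qquad\beta_j=\frac{b_ja_j}{s_j}.$$
Since β_j min(t,s_j) ≤ b_j min(t,a_j) for all t, we have ‖Σβ_j1_{(0,s_j)}‖_X ≤ ‖f‖_X. Hölder's inequality and (10) now give
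$$\int g\,T_mf\le C_m\,q^2S_m\|f\|_X .$$
As T_mf is nonincreasing, the supremum of the left side over g is ‖T_mf‖_Y. ∎

## 7. The counterexample: proof of Theorem 6(b)

The geometry is adapted from the counterexample to the Kurdyka–Łojasiewicz inequality in [BDLM].

Let Ω be the open disc of radius 2 centered at the origin. For j ≥ 2 put ρ_j = 2−1/j. Start from the closed disc of radius ρ_j. Add j equally spaced points of the circle of radius ρ_{j+1} one at a time, taking the convex hull each time. Then pass to the disc of radius ρ_{j+1}, and repeat with j+1. This produces convex bodies K₁ ⊊ K₂ ⊊ … exhausting Ω.

We have ρ_{j+1}cos(2π/j) ≤ ρ_{j+1}(1−8/j²) ≤ ρ_j. So each added point lies at distance at least ρ_{j+1}−ρ_j = 1/(j(j+1)) from the preceding body. With d_k = dist(·,K_k) and δ_k = max_{K_{k+1}} d_k > 0, it follows that
$$\sum_k\delta_k\ge\sum_{j\ge2}\frac1{j+1}=\infty .$$

Let w = exp(−Σa_kd_k), with a_k > 0 to be chosen. The sum is locally finite in Ω, so w is positive and log-concave. The number
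$$m_k=\mu\big(K_{k+1}\cap\{d_k>\delta_k/2\}\big)>0$$
depends only on a₁, …, a_k. Put a₁ = 1, and choose a_{k+1} so large that 4π·exp(−a_{k+1}δ_{k+1}/4) < m_k. Then μ{d_{k+1} > δ_{k+1}/4} < μ{d_k > δ_k/2}. Hence the intervals
$$J_k=\big(\mu\{d_k>\delta_k/2\},\ \mu\{d_k>\delta_k/4\}\big)$$
are disjoint. They tend to 0, since μ(Ω∖K_k) → 0.

The function d_k is 1-Lipschitz. By (4), its distribution function ν satisfies −ν′ ≥ I(ν) a.e. Therefore ∫_{J_k} dt/I(t) ≥ δ_k/4, and
$$\|T_11\|_\infty=\int_0^\ell\frac{dt}{I(t)}=\infty .$$
On the other hand, an admissible Lipschitz function vanishes somewhere in Ω, so ‖u‖_∞ ≤ 4‖∇u‖_∞. Thus S₁ ≤ 4. ∎
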